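# Biorbital functions and a character formula for affine Hecke algebras

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $\mathbf F_q^*$ act on the plane $\mathbf F_q^2$ with weights $1,-1$. The invariant functions supported on the two axes form a space of dimension $3$. The characteristic function of an axis has its Fourier transform supported on an axis. Orthogonal to these two functions is the function $f$ equal to $1-q$ at the origin and to $1$ elsewhere on the axes, and the restriction of $\hat f$ to the axes is $-q^{-1}f$. In each case the proportion of the $L^2$-mass which stays on the axes is a power of $q$. We shall prove this for every cyclically graded reductive Lie algebra, compute the exponents, and use them to count the simple modules of affine Hecke algebras at roots of unity.

**0.2.** Let $G$ be a connected reductive group over $\mathbf F_q$ with a semisimple automorphism $\vartheta$ defined over $\mathbf F_q$. As in [L1], the characteristic is assumed to be large. Let $K=(G^\vartheta)^0$ and $\zeta\in\mathbf F_q^*$, and let $E=\mathfrak g_\zeta$ be the $\zeta$-eigenspace of $\vartheta$ in $\mathfrak g$. Its dual is $\mathfrak g_{\zeta^{-1}}$. We set
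$$n=\dim E-\dim K,\qquad r=\operatorname{rank}K.$$
Let $\mathcal C$ be the space of $K(\mathbf F_q)$-invariant functions on $E(\mathbf F_q)$. Let $\mathcal C_+$ (resp. $\mathcal C_-$) consist of the $f\in\mathcal C$ such that $f$ (resp. $\hat f$) is supported on nilpotent elements, and let $p_\pm$ be the orthogonal projection onto $\mathcal C_\pm$. We call the elements of
$$\mathcal B=\mathcal C_+\cap\mathcal C_-$$
*biorbital*. Lusztig [L1, 0.3(a)] asked for a description of $\mathcal B$. He gave one for cyclic quivers, having treated $\zeta=1$ earlier.

**0.3.** The space $\mathcal C_+$ has two gradings (see 2.5).

The first comes from parabolic induction. A function has degree $\mu$ if it is a sum of functions induced from cuspidal functions for $\vartheta$-stable Levi subgroups $L$ with $\dim\mathfrak l_\zeta-\dim L^\vartheta=\mu$.

The second, the *level* $\nu$, is defined in the same way using the spiral induction of [LY], which starts from $\mathbf Z$-graded subalgebras. The smallest level is $-r$; it consists of the functions spirally induced from a torus.

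We prove the following (Theorems 2.5, 2.6, 3.4).

(a) *The operator $p_+p_-$ acts on $\mathcal C_+^{\mu,\nu}$ as $q^{\nu-\mu}$. Hence $\mathcal B=\bigoplus_\nu\mathcal B^\nu$, where $\mathcal B^\nu=\mathcal C_+^{\nu,\nu}$.*

(b) *The characteristic functions of the Frobenius-stable simple $K$-equivariant perverse sheaves on $E$ with nilpotent support and nilpotent Fourier support form a basis of $\mathcal B$.*

(c) *Let $P$ run over the $K(\mathbf F_q)$-classes of $\vartheta$-stable parabolic $\mathbf F_q$-subgroups of $G$, with Levi subgroups $L_P$. Let $\epsilon_P$ be $-1$ raised to the split rank of $Z(L_P)\cap K$. Then*
$$\sum_P\epsilon_P\dim\mathcal B^\nu(L_P)=\delta_{\nu,n}\sum_P\epsilon_P\dim\mathcal C_+^\nu(L_P).$$

The term $P=G$ occurs once in (c), so (c) computes $\dim\mathcal B^\nu$ by induction.

**0.4.** Now let $G$ be a complex connected reductive group with simply connected derived group. Let $s$ lie in a maximal torus, and let $\zeta\in\mathbf C^*-\{1\}$. Let $b(G)$ be the number of simple modules with central character $s$ of the affine Hecke algebra with parameter $\zeta$ whose centre is the representation ring of $G$. Let $a(G)$ be the number of pairs consisting of a nilpotent $Z_G(s)$-orbit in $\{x;\operatorname{Ad}(s)x=\zeta x\}$ and an irreducible equivariant local system on it. We call $(G,s)$ *balanced* if there are as many roots with $\alpha(s)=\zeta$ as with $\alpha(s)=1$. From 0.3(c) we deduce (Theorem 4.3):

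(a) *Let $P$ run over the $Z_G(s)$-classes of parabolic subgroups containing $s$, and choose Levi subgroups $L_P\ni s$. Then*
$$\sum_P(-1)^{\dim Z(L_P)}\,b(L_P)=\begin{cases}\sum_P(-1)^{\dim Z(L_P)}\,a(L_P)&\text{if }(G,s)\text{ is balanced,}\\ 0&\text{otherwise.}\end{cases}$$

So in every type and at every root of unity $\zeta\neq1$, the number of simple modules is obtained by counting orbits and local systems. No intersection cohomology has to be computed. For $GL_n$, (a) is a form of the denominator identity of affine $\mathfrak{sl}_m$, where $m$ is the order of $\zeta$. In 5.1 we write out the resulting generating function for $Sp_{2n}$.

**0.5.** For $\vartheta$ inner and $\zeta\ne1$, Lusztig conjectured [L1, 3.3(e)] that the complexes induced from $\vartheta$-stable Borel subgroups span the same $\mathbf Q(\mathbf v)$-vector space as their simple summands. In 4.4 we give a necessary and sufficient condition for this, and in 5.2 we show:

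(a) *The conjecture is false for $G=SO_{25}$, $K=SO_9\times SO_{16}$, $\zeta=-1$.*

**0.6.** The simple modules in 0.4 were classified by Kazhdan and Lusztig [KL] when $\zeta$ is not a root of unity, and by Xi [X] when $\zeta$ is not a root of the Poincaré polynomial. At other roots of unity there are explicit results for type $A$ [A], for type $B$ under restrictions on $s$ [VV], and, on the geometric side, for classical groups with $\zeta=-1$ [VX]. The link between simple modules and biorbital complexes is due to Grojnowski [G] and Liu [Li]. For the structure of antiorbital complexes see [LY], [LTVX]. We obtain a count of the biorbital complexes and a test for biorbitality (2.6), but not a closed list of their supports.

For $\zeta=1$, the relation between Fourier transform and Alvis–Curtis duality goes back to Kawanaka [Kw] and Lusztig [L2]. Our main tool, Theorem 2.3, compares the dualities for $K$ and for $K\times\mathbf G_m$. In §3 the square of the duality replaces the Casimir operator in Kac's proof of the character formula [K]; compare [SV] for Hall algebras. The systems in 3.1 are of the kind studied in [AM] and [KS].

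**0.7. Notation.** Functions are complex valued, and we fix an isomorphism $\bar{\mathbf Q}_l\cong\mathbf C$. Sums over a variety, and cardinalities, refer to $\mathbf F_q$-points. We set $v=q^{-1/2}$, while $\mathbf v$ is an indeterminate. The Fourier transform is normalized to be unitary.

The *faces* of a real central hyperplane arrangement are relatively open, and their spans are the *flats*. We write $F\le F'$ if $F\subset\overline{F'}$. We write $FF'$ for the face containing $\lambda+\varepsilon\lambda'$, where $\lambda\in F$, $\lambda'\in F'$ and $\varepsilon>0$ is small. We set $\epsilon_F=(-1)^{\dim F}$.

## Contents

1. Induction and duality.
2. Biorbital functions.
3. A character formula.
4. Affine Hecke algebras.
5. Classical groups.

## 1. Induction and duality

**1.1.** We are in the setup of 0.2. Let $S$ be a maximal split torus of $K$, with relative Weyl group $W$. Let $\mathfrak a_0=X_*(S)\otimes\mathbf R$ and $\mathfrak a=\mathfrak a_0\oplus\mathbf R$. A point $(y,t)\in\mathfrak a$ grades $\mathfrak k$ and $E$: the $\alpha$-weight space of $\mathfrak k$ has degree $\alpha(y)$, and that of $E$ has degree $\alpha(y)-t$.

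Consider in $\mathfrak a$ the hyperplane $t=0$, the hyperplanes $\alpha(y)=0$ for the nonzero weights $\alpha$ of $\mathfrak g$, and the hyperplanes $\alpha(y)=t$ for the weights $\alpha$ of $E$. A face is *positive*, *horizontal* or *negative* according to the sign of $t$.

A face $F$ determines a parabolic subgroup $P_F=K_FU_F$ of $K$. It also determines the parts $E_F$, $E_F^+$ of $E$ of degree $0$ and of positive degree. Its stabilizer $W_F$ fixes it pointwise and is the relative Weyl group of $K_F$. Let $n_F=\dim E_F-\dim K_F$. Let $\mathcal C_F$ be the space of $K_F(\mathbf F_q)$-invariant functions on $E_F(\mathbf F_q)$, with inner product
$$(\phi,\phi')=|K_F|^{-1}\sum_x\phi(x)\overline{\phi'(x)}.$$
The objects $K_F,E_F,W_F,n_F,\mathcal C_F$ depend only on the span of $F$, and we also index them by flats.

The $W$-orbits of horizontal faces correspond to the classes of $P$ in 0.3(c). For corresponding $F$ and $P$ we have $\epsilon_F=\epsilon_P$, and $(K_F,E_F)$ is the pair attached to $L_P$.

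**1.2.** Let $c_F=\dim E_F^++\dim U_F$. For $\phi\in\mathcal C_F$, let $\tilde\phi$ be its pullback to $E_F\oplus E_F^+$, extended by zero to $E$. Define
$$\operatorname{Res}_Ff(x)=v^{c_F}\sum_{z\in E_F^+}f(x+z),\qquad \operatorname{Ind}_F\phi(x)=\frac{v^{c_F}}{|K_F|}\sum_{k\in K}\tilde\phi(kx).$$
These maps are adjoint. Replacing $(K,E)$ by $(K_F,E_F)$, we get maps $\operatorname{Res}^F_{F'}$, $\operatorname{Ind}^F_{F'}$ between $\mathcal C_F$ and $\mathcal C_{F'}$ for $F\le F'$. They are transitive and compatible with $W$. Everything below applies equally to $(K_F,E_F)$ and the faces $\ge F$.

**1.3.** Let $F,F'$ be faces. For signs $a,b\in\{+,0,-\}$, let $e_{ab}$ (resp. $k_{ab}$) be the dimension of the part of $E$ (resp. $\mathfrak k$) whose degrees for $F,F'$ have signs $a,b$. Set
$$\langle F,F'\rangle=e_{+-}+e_{-+}-k_{+-}-k_{-+}.$$
We show the Mackey formula
$$\operatorname{Res}_F\operatorname{Ind}_{F'}\phi'=\sum_{w\in W_F\backslash W/W_{F'}}v^{\langle F,wF'\rangle}\operatorname{Ind}^F_{F\cdot wF'}\operatorname{Res}^{wF'}_{wF'\cdot F}(w\phi').\tag{a}$$

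We have
$$(\operatorname{Ind}_F\phi,\operatorname{Ind}_{F'}\phi')=\frac{v^{c_F+c_{F'}}}{|K_F||K_{F'}|}\sum_{k\in K}\sum_{x\in E}\tilde\phi(kx)\overline{\tilde\phi'(x)}.$$
The inner sum depends only on the double coset $P_FkP_{F'}$. After replacing $F'$ by $wF'$, it is enough to compute the contribution of $P_FP_{F'}$. Now
$$\frac{|P_FP_{F'}|}{|K_F||K_{F'}|}=\frac{q^{k_{++}+k_{+-}+k_{-+}}}{|K_{FF'}|},$$
$$\sum_x\tilde\phi(x)\overline{\tilde\phi'(x)}=q^{e_{++}}v^{-e_{0+}-k_{0+}-e_{+0}-k_{+0}}\,|K_{FF'}|\,(\operatorname{Res}^F_{FF'}\phi,\operatorname{Res}^{F'}_{F'F}\phi').$$
The exponents of $v$ add up to $\langle F,F'\rangle$, and (a) follows by adjointness.

**1.4.** Let $\mathfrak b$ be either $\mathfrak a_0$ or $\mathfrak a$. In 1.4 and 1.5 we use only the faces contained in $\mathfrak b$.

We call $\phi\in\mathcal C_C$ *$\mathfrak b$-cuspidal* if $\operatorname{Res}^C_F\phi=0$ for all $F>C$. This condition depends only on the span of $C$. By adjointness and transitivity, $\mathcal C$ is spanned by the functions $\operatorname{Ind}_C\phi$ with $\phi$ $\mathfrak b$-cuspidal. If $\phi,\phi'$ are $\mathfrak b$-cuspidal and $C,C'$ span $Y,Y'$, then 1.3(a) gives
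$$(\operatorname{Ind}_C\phi,\operatorname{Ind}_{C'}\phi')=\sum_{w\in W/W_{Y'};\ wY'=Y}v^{\langle C,wC'\rangle}(\phi,w\phi').\tag{a}$$
Thus $\mathcal C$ is an orthogonal direct sum of *series*, indexed by the $W$-orbits of flats in $\mathfrak b$.

**1.5.** Let $C,C'$ be faces with the same span $Y$. We need the standard identity
$$\sum_{F\subset Y;\ FC=C'}\epsilon_F=\begin{cases}\epsilon_C&\text{if }C'=-C,\\0&\text{otherwise.}\end{cases}\tag{a}$$
The sum is the compactly supported Euler characteristic of the union of these faces. If $C'=-C$, the union is $-C$. Otherwise some hyperplane has $C$ and $C'$ strictly on the same side. A line parallel to a fixed vector of $C$ then meets the union in the empty set or in an interval $[a,b)$ with $a$ finite. Such an interval has Euler characteristic $0$, which proves (a).

For a $W$-stable set $\Sigma$ of faces, let
$$\mathbf D_\Sigma=\sum_{F\in W\backslash\Sigma}\epsilon_F\operatorname{Ind}_F\operatorname{Res}_F.$$
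This operator is self-adjoint. If $\phi\in\mathcal C_C$ is $\mathfrak b$-cuspidal, then
$$\mathbf D_\Sigma\operatorname{Ind}_C\phi=\sum_{F\in\Sigma;\ F\subset Y}\epsilon_F\,v^{\langle FC,C\rangle}\operatorname{Ind}_{FC}\phi.\tag{b}$$
Indeed, apply 1.3(a) and replace $F$ by $w^{-1}F$. We obtain a sum over the $W_C$-orbits in $\Sigma$. By cuspidality only the faces in $Y$ contribute, and these are fixed by $W_C$. Finally, $\langle F,C\rangle=\langle FC,C\rangle$.

Let $\Sigma$ be the set of all faces in $\mathfrak b$. Since $\langle-C,C\rangle=n-n_C$, we deduce from (a) and (b) that
$$\mathbf D_\Sigma\operatorname{Ind}_C\phi=\epsilon_Cv^{n-n_C}\operatorname{Ind}_{-C}\phi,\qquad \mathbf D_\Sigma^2\operatorname{Ind}_C\phi=q^{n_C-n}\operatorname{Ind}_C\phi.\tag{c}$$
In particular $\mathbf D_\Sigma$ is invertible. We denote it by $\mathbf D_0$ if $\mathfrak b=\mathfrak a_0$ and by $\mathbf D$ if $\mathfrak b=\mathfrak a$.

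## 2. Biorbital functions

**2.1.** We recall the graded Jacobson–Morozov theorem. Let $e\in E(\mathbf F_q)$ be nilpotent, and suppose that it is an eigenvector for an $\mathbf F_q$-cocharacter $y$ of $K$ (possibly trivial). A homogeneous $\mathfrak{sl}_2$-triple through $e$ gives an $\mathbf F_q$-cocharacter $h$ of $K$ which commutes with $y$. For the grading defined by $h$,
$$e\in E(2),\qquad[\mathfrak k(j),e]=E(j+2)\quad(j\ge0).$$
The centralizer in $K$ of $e,h,y$ is reductive.

We also use the following remark, proved by successive approximation in the degree.

(a) *Let $\lambda\in\mathfrak a$ be an integral point with face $F$, and let $e\in E_F(\mathbf F_q)$. Assume that for each $j>0$, the bracket with $e$ maps the degree $j$ part of $\mathfrak k$ onto the degree $j$ part of $E$. Then $e+E_F^+(\mathbf F_q)$ is a single $U_F(\mathbf F_q)$-orbit.*

**2.2.** We show:

(a) *$\mathcal C_+$ (resp. $\mathcal C_-$) is the sum of the images of $\operatorname{Ind}_F$ for $F$ positive (resp. negative).*

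(b) *If $F$ is horizontal, then $\operatorname{Ind}_F$ and $\operatorname{Res}_F$ commute with $p_+$ and $p_-$.*

If $F$ is positive, then $E_F\oplus E_F^+$ is contracted to $0$ by a cocharacter of $K$, so it consists of nilpotent elements. Conversely, let $e$ be nilpotent. After conjugation we may assume that $h$ has values in $S$. Let $F$ be the face of $(h,2)$. By 2.1(a), $\operatorname{Ind}_F$ sends the characteristic function of $K_F(\mathbf F_q)e$ to a positive multiple of that of $K(\mathbf F_q)e$. This proves (a) for $\mathcal C_+$.

The Fourier transform of $\tilde\phi$ is a multiple of the pullback of $\hat\phi$ to the annihilator of $E_F^+$, extended by zero. Hence, up to a nonzero scalar, Fourier transform carries induction on $E$ for $(y,t)$ to induction on $\mathfrak g_{\zeta^{-1}}$ for $(y,-t)$. This proves (a) for $\mathcal C_-$.

Let $F$ be horizontal, $x\in E_F$ and $z\in E_F^+$. Then $x+z$ is nilpotent if and only if $x$ is. This proves (b) for $p_+$, and Fourier transform gives it for $p_-$.

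**Theorem 2.3.** *We have $\mathbf D=\mathbf D_0(1-p_+-p_-)$.*

Write $\mathbf D=\mathbf D_++\mathbf D_0+\mathbf D_-$ according to the signs of the faces. It is enough to show that $\mathbf D_\pm=-\mathbf D_0p_\pm$. We treat the upper sign; the other is identical.

The operator $\mathbf D_+$ is self-adjoint, and by 2.2(a) its image lies in $\mathcal C_+$. So it vanishes on the orthogonal complement of $\mathcal C_+$. By 2.2(a) again, $\mathcal C_+$ is spanned by the functions $\operatorname{Ind}_C\phi$ with $C$ positive and $\phi$ $\mathfrak a$-cuspidal. For such a $C$, the face $FC$ is positive exactly when $F$ is positive or horizontal. Since $-C$ is negative, 1.5(a),(b) give
$$(\mathbf D_++\mathbf D_0)\operatorname{Ind}_C\phi=0.$$
The theorem is proved.

**2.4.** We show:

(a) *Let $C$ be a positive face which carries a nonzero $\mathfrak a$-cuspidal function $\phi$. Then $n_C\ge-r$, with equality if and only if $C$ is open in $\mathfrak a$.*

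Choose $e$ with $\phi(e)\ne0$. Suppose that a point $\lambda$, with face $F$, satisfies the assumptions of 2.1(a) for $(K_C,E_C,e)$. Then $\operatorname{Res}^C_{CF}\phi(e)\ne0$. By cuspidality $CF=C$, that is, $\lambda$ lies in the span of $C$.

Take an integral point $(y,t)\in C$ and choose $h$ as in 2.1. After conjugating by $K_C(\mathbf F_q)$, we can apply the previous remark to $\lambda=(h,2)$. It follows that $h$ is central in $K_C$ and that $[\mathfrak k_C,e]=E_C$. The stabilizer $R$ of $e$ in $K_C$ is therefore reductive, and $n_C=-\dim R$.

Now let $y'$ be any $\mathbf F_q$-cocharacter of $R$. After conjugation the same remark applies to $\lambda=(y',0)$, so $y'$ is central in $K_C$. Since $R^0$ is quasi-split, it must be a torus. Hence $n_C\ge-r$.

If equality holds, then $R^0$ is a maximal torus of $K_C$, so it contains the image of $h$. Then $e=0$, $E_C=0$ and $K_C$ is a torus. All restrictions from $C$ are now identity maps, so $C$ is open. The converse is clear.

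**2.5.** Let $\mathcal C^\nu$ be the sum of the series for $\mathfrak b=\mathfrak a$ whose flats satisfy $n_Y=\nu$. This is the grading by *level*. The subspaces $\mathcal C_\pm$ are graded, by 2.2(a). Induction preserves the level by transitivity, and restriction preserves it by adjointness. By 2.4, all levels in $\mathcal C_+$ are $\ge-r$, and $\mathcal C_+^{-r}$ is spanned by the functions $\operatorname{Ind}_C1$ with $C$ open and positive.

For $F$ horizontal, let $\Psi_F^\nu\subset\mathcal C_F$ be the space of $\mathfrak a_0$-cuspidal functions of level $\nu$ with nilpotent support. Set
$$\mathcal C_+^{\mu,\nu}=\sum_{F\text{ horizontal};\ n_F=\mu}\operatorname{Ind}_F\Psi_F^\nu.$$
Horizontal induction and restriction commute with $p_+$ and with the projections onto the levels. So, by 1.4, $\mathcal C_+$ is the orthogonal direct sum of the spaces $\mathcal C_+^{\mu,\nu}$.

**Theorem.** *On $\mathcal C_+^{\mu,\nu}$ we have $p_+p_-=q^{\nu-\mu}$. This space is zero unless $\mu\ge\nu\ge-r$, and $\mathcal B=\bigoplus_\nu\mathcal C_+^{\nu,\nu}$.*

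For $f\in\mathcal C_+$ we have $(1-p_+-p_-)^2f=p_+p_-f$. Since $\mathbf D_0$ commutes with $p_\pm$, Theorem 2.3 gives
$$p_+p_-f=\mathbf D_0^{-2}\mathbf D^2f.\tag{a}$$
By 1.5(c), on $\mathcal C_+^{\mu,\nu}$ we have $\mathbf D^2=q^{\nu-n}$ and $\mathbf D_0^2=q^{\mu-n}$. This proves the first assertion. The others follow, because $(p_+p_-f,f)=\|p_-f\|^2\le\|f\|^2$, with equality exactly when $f\in\mathcal C_-$.

**2.6.** Let $\mathfrak O_+$ (resp. $\mathfrak O_-$) be the finite set of simple $K$-equivariant perverse sheaves on $E$, over $\bar{\mathbf F}_q$, which have nilpotent support (resp. whose Fourier transform has nilpotent support). Let $\mathfrak Q=\mathfrak O_+\cap\mathfrak O_-$. We give each Frobenius-stable $A\in\mathfrak O_+\cup\mathfrak O_-$ a Weil structure of weight $0$, and write $\chi_{A,k}$ for its characteristic function over $\mathbf F_{q^k}$.

**Theorem.** *The functions $\chi_{A,1}$, for the Frobenius-stable $A\in\mathfrak Q$, form a basis of $\mathcal B$.*

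Choose $N$ such that the $N$-th power of Frobenius fixes each element of $\mathfrak O_\pm$, and let $k$ run over $1+N\mathbf N$. The $\chi_{A,k}$ with $A\in\mathfrak O_\pm$ Frobenius-stable form a basis of $\mathcal C_\pm(\mathbf F_{q^k})$. For large $k$, the $\chi_{A,k}$ with $A\in\mathfrak O_+\cup\mathfrak O_-$ are linearly independent, because $\sum_x\chi_{A,k}(x)\overline{\chi_{A',k}(x)}$ tends to $\delta_{A,A'}$ [Kz, 1.7.2]. So the theorem holds over $\mathbf F_{q^k}$ for large $k$. It remains to show that $\dim\mathcal B(\mathbf F_{q^k})$ is independent of $k$, after $N$ is replaced by a multiple.

Let $\Pi_k$ be the characteristic polynomial of $p_+p_-$ on $\mathcal C_+(\mathbf F_{q^k})$. This operator comes from a functor on Weil complexes, composed of two Fourier transforms and two restrictions to a nilpotent cone. Hence each coefficient of $\Pi_k$ is a finite linear combination of functions $k\mapsto\gamma^k$ with $\gamma\in\mathbf C^*$. Enlarge $N$ so that $q^N$ and the numbers $\gamma^N$ generate a torsion-free group. The functions $q^{\pm k},\gamma^k$ on $1+N\mathbf N$ then generate an integral domain.

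By Theorem 2.5, for each $k$ we have
$$\Pi_k(z)=\prod_{j\in J}(z-q^{-jk})$$
for one of finitely many multisets $J$ of integers. Suppose that no single $J$ served for all $k$. For each $J$, choose a coefficient of the difference of the two sides which is not identically zero. The product of these nonzero elements of our domain would vanish, a contradiction. So the multiplicity of the eigenvalue $1$ is constant, and the theorem is proved.

In particular, by 2.5(a), a Frobenius-stable $A\in\mathfrak O_+$ lies in $\mathfrak Q$ if and only if $\mathbf D_0^2\chi_{A,1}=\mathbf D^2\chi_{A,1}$. This test involves no Fourier transform.

## 3. A character formula

**3.1.** In this section all faces and flats lie in $\mathfrak a_0$.

A *system* $N$ consists of finite-dimensional vector spaces $N_F$, depending only on the span of $F$, and of maps
$$i^F_{F'}:N_{F'}\to N_F,\qquad\rho^F_{F'}:N_F\to N_{F'}\qquad(F\le F').$$
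The maps are required to be transitive, to be the identity for $F=F'$, and to be unchanged when $(F,F')$ is replaced by $(F_1,F_1F')$, where $F_1$ has the same span as $F$. We also require
$$\rho^F_{F'}\,i^F_{F''}=v^{\langle F',F''\rangle}\,i^{F'}_{F'F''}\,\rho^{F''}_{F''F'}.\tag{a}$$
Systems form an abelian category whose objects have finite length.

Let $Y$ be a flat. Let $M^Y_F$ have as basis the faces $C\ge F$ which span $Y$. If $F_1$ and $F$ have the same span, we identify $M^Y_F$ with $M^Y_{F_1}$ by $C\mapsto F_1C$. Let $i^F_{F'}$ be the inclusion, and let
$$\rho^F_{F'}C=\begin{cases}v^{\langle F',C\rangle}F'C&\text{if }F'\subset Y,\\0&\text{otherwise.}\end{cases}$$
This defines a system. Indeed, (a) follows from $\langle F',C\rangle=\langle F',F''\rangle+\langle F''F',C\rangle$ for $C\ge F''$.

The system $M^Y$ is generated by its one-dimensional component at $Y$. Its largest proper subsystem therefore consists of the vectors killed by all $\rho^F_C$ with $C$ spanning $Y$. In $M^Y_F$ these vectors form the radical of the form $(C,C')\mapsto v^{\langle C,C'\rangle}$. Let $L^Y$ be the simple quotient of $M^Y$.

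Every simple system $N$ is of the form $L^Y$. Indeed, take $Y$ maximal with $N_Y\ne0$, and take $0\neq x\in N_Y$. By (a), $C\mapsto i^F_Cx$ is a nonzero morphism $M^Y\to N$.

We show:

(b) *Every composition factor of the kernel of $M^Y\to L^Y$ is of the form $L^Z$ with $Z\subsetneq Y$ and $n_Z=n_Y$.*

The inclusion is clear. Let $F$ span $Z$. By 1.5(a), the operator $\sum_{F'\ge F}\epsilon_{F'}i^F_{F'}\rho^F_{F'}$ has square $q^{n_Y-n_Z}$ on $M^Y_F$, exactly as in 1.5(c). On $L^Z_F\ne0$ only the term $F'=F$ survives, so the square is $1$. This proves (b).

**3.2.** For a system $N$, let
$$\mathcal K(N)=\bigoplus_FN_F\otimes\mathrm{or}_F,$$
where $\mathrm{or}_F$ is the orientation line of $F$. The cellular boundary and the maps $i^F_{F'}$ make this a complex, graded by $\dim F$. The functor $\mathcal K$ is exact. We show:

(a) *If $n_Y\ne n$, then $\mathcal K(L^Y)$ is acyclic.*

The complex $\mathcal K(M^Y)$ is the direct sum, over the faces $C$ spanning $Y$, of the Borel–Moore cellular complexes of the cones $\bar C$. Since $n_Y\neq n$, the flat $Y$ is not the smallest one, so no $\bar C$ is a linear subspace. Hence $\mathcal K(M^Y)$ is acyclic. Now (a) follows from 3.1(b) by induction on $\dim Y$.

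**3.3.** Let $\tilde W=W$. When $S$ is a maximal torus of $G$ we also allow $\tilde W=N_{G^\vartheta}(S)/S$; this will be used in 5.2. In both cases the stabilizer $\tilde W_F$ of a face fixes it pointwise. It acts on $\mathcal C_F$, and $W_F$ acts trivially. We show:

(a) *If $\mu\neq n$, then $\sum_{F\bmod\tilde W}\epsilon_F\dim\bigl((\mathcal C_F)_+^{\mu,\nu}\bigr)^{\tilde W_F}=0$.*

Let $Y$ run over the flats with $n_Y=\mu$. The map
$$\bigoplus_YM^Y_F\otimes\Psi^\nu_Y\longrightarrow(\mathcal C_F)_+^{\mu,\nu},\qquad C\otimes\psi\mapsto\operatorname{Ind}^F_C\psi,$$
is surjective and $\tilde W_F$-equivariant. It remains surjective on the $W_F$-invariants.

By 1.4(a), the inner product pulls back on these invariants to the restriction of an orthogonal sum of forms. The form on the summand $Y$ is $|W_F/W_Y|$ times the tensor product of the form $v^{\langle C,C'\rangle}$ and the inner product of $\Psi_Y^\nu$. The orthogonal sum is $W_F$-invariant, so the radical of its restriction is the space of invariants of its radical. Hence
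$$(\mathcal C_F)_+^{\mu,\nu}\cong\Bigl(\bigoplus_YL^Y_F\otimes\Psi_Y^\nu\Bigr)^{W_F}.$$
The sum in (a) is therefore the Euler characteristic of $\bigl(\bigoplus_Y\mathcal K(L^Y)\otimes\Psi_Y^\nu\bigr)^{\tilde W}$. This complex is acyclic by 3.2(a), and (a) follows.

**Theorem 3.4.** *Let $F$ run over the $\tilde W$-orbits of horizontal faces, and let $\mathcal B_F$ be the space of biorbital functions on $E_F$. Then*
$$\sum_F\epsilon_F\dim(\mathcal B_F^\nu)^{\tilde W_F}=\delta_{\nu,n}\sum_F\epsilon_F\dim\bigl((\mathcal C_F)_+^\nu\bigr)^{\tilde W_F}.\tag{a}$$
*At the smallest level we have, more simply,*
$$\sum_F\epsilon_F\dim(\mathcal B_F^{-r})^{\tilde W_F}=\delta_{-r,n}\sum_F\epsilon_F\dim\bigl((\mathcal C_F)_+\bigr)^{\tilde W_F}.\tag{b}$$

Let $\chi^{\mu,\nu}$ be the alternating sum in 3.3(a). By Theorem 2.5, the left side of (a) is $\chi^{\nu,\nu}$, which vanishes unless $\nu=n$. The sum on the right side of (a) is $\sum_\mu\chi^{\mu,\nu}=\chi^{n,\nu}$. This proves (a).

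The sum on the right side of (b) is $\sum_\nu\chi^{n,\nu}$. If $n=-r$, the inequalities $\mu\ge\nu\ge-r$ leave only the term $\nu=-r$. This proves (b).

Note that the dimensions on the right side of (b) are numbers of rational nilpotent orbits.

## 4. Affine Hecke algebras

**4.1.** Assume now that $S$ is a maximal torus of $G$, that $\vartheta=\operatorname{Ad}(s)$ with $s\in S(\mathbf F_q)$, and that $\zeta\ne1$. Then $n=-r$ if and only if $(G,s)$ is balanced.

For an open face $C\subset\mathfrak a$, let $I_C$ be the direct image of the constant perverse sheaf under the proper map
$$\tilde E_C=K\times^{P_C}E_C^+\longrightarrow E.$$
Let $\mathfrak P_+$ (resp. $\mathfrak P_-$) be the set of simple perverse sheaves which occur, up to shift, in some $I_C$ with $C$ positive (resp. negative).

We call $C$ a *boundary chamber* if $t=0$ is one of its walls. Up to shift, the $I_C$ for the boundary chambers are the complexes attached in [L1, 3.3] to the $K$-orbits of $\vartheta$-stable Borel subgroups. Let $\mathfrak Q'$ be the set of their simple summands.

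A semisimple complex has a class in the $\mathbf Q(\mathbf v)$-vector space with basis the simple perverse sheaves, where $\mathbf v$ records shifts. We use the following theorem of Lusztig and Yun [LY, §8, §11], for the block of the maximal torus.

(a) *The classes of the $I_C$ with $C$ positive span the space with basis $\mathfrak P_+$.*

By Fourier transform, the same holds for negative $C$ and $\mathfrak P_-$.

**4.2.** We show:

(a) *$\mathfrak P_+\cap\mathfrak P_-=\mathfrak Q'$.*

(b) *Replace $q$ by a sufficiently large power. Then $\sharp\mathfrak Q'=\dim\mathcal B^{-r}$. Moreover, as $C$ runs over the boundary chambers, the classes of the $I_C$ and the functions $\operatorname{Ind}_C1$ span spaces of the same dimension.*

Statement (a) is known in substance ([G], [Li]); we include a proof. The space $\operatorname{Ext}^*_K(I_C,I_{C'})$ is the equivariant Borel–Moore homology of $\tilde E_C\times_E\tilde E_{C'}$. This variety is the union of the vector bundles
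$$Z_{C,wC'}=K\times^{P_C\cap P_{wC'}}(E_C^+\cap E^+_{wC'})\qquad(w\in W)$$
over the $K$-orbits on pairs of Borel subgroups of $K$. Hence the classes of their closures form a basis over $H^*_K(\tilde E_C)$, and
$$\sum_j\dim\operatorname{Ext}_K^j(I_C,I_{C'})\,\mathbf v^j=(1-\mathbf v^2)^{-r}\sum_{w\in W}\mathbf v^{\langle C,wC'\rangle}.\tag{c}$$

Let $C$ be positive and $C'$ negative. A generic segment from $C$ to $wC'$ passes through a boundary chamber $C''$, and no hyperplane separates $C''$ from both $C$ and $wC'$. So the lengths of the relative positions of $P_C,P_{C''},P_{wC'}$ add. Also, the subspaces $E_C^+\cap E^+_{C''}$ and $E^+_{C''}\cap E^+_{wC'}$ are transversal in $E^+_{C''}$, with intersection $E^+_C\cap E^+_{wC'}$. The convolution of the classes for $(C,C'')$ and $(C'',wC')$ is therefore the class for $(C,wC')$, plus terms supported over smaller $K$-orbits.

It follows that every morphism $I_C\to I_{C'}[j]$ factors through a sum of shifts of complexes $I_{C''}$, with $C''$ boundary chambers. Applying this to a common simple summand, we get $\mathfrak P_+\cap\mathfrak P_-\subset\mathfrak Q'$. The opposite inclusion holds because $I_C$ does not change across the wall $t=0$. This proves (a).

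On simple perverse sheaves, the Ext pairing has a matrix congruent to the identity modulo $\mathbf v$. So it is nondegenerate on every subspace defined over $\mathbf Q(\mathbf v)$. Thus any family of classes $I_C$ spans a space whose dimension is the rank of the corresponding matrix (c).

By 1.4(a), the Gram matrix of the functions $\operatorname{Ind}_C1$ is, up to a scalar, the same matrix at $\mathbf v=v$. For large $q$ all these ranks agree. Apply this to the positive chambers, the negative chambers, all chambers, and the boundary chambers. Using (a) and 4.1(a), we obtain (b).

**Theorem 4.3.** *Formula 0.4(a) holds for every $(G,s,\zeta)$ as in 0.4.*

By Ginzburg's classification [CG, 8.1.5, 8.6.12], the simple modules with central character $s$ correspond bijectively to the elements of $\mathfrak Q'$, defined over $\mathbf C$. The same holds for each $L_P$.

Specialize $(s,\zeta)$ to a finite field of large characteristic, preserving the two sets of roots $\{\alpha(s)=1\}$ and $\{\alpha(s)=\zeta\}$. By the usual comparison [BBD, §6], this preserves the numbers $\sharp\mathfrak Q'$ and $a$ for each $L_P$. Enlarge the field so that 4.2(b) applies to each $L_P$, and so that Frobenius fixes all the orbits and local systems counted by $a(L_P)$. Then $b(L_P)=\dim\mathcal B_F^{-r}$ and $a(L_P)=\dim(\mathcal C_F)_+$, where $F$ corresponds to $P$. The theorem now follows from 3.4(b) with $\tilde W=W$.

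**4.4.** By Theorem 2.5, $\mathcal B^{-r}$ is spanned by the functions induced from the nilpotent $\mathfrak a_0$-cuspidal functions of balanced Levi subgroups. The functions $\operatorname{Ind}_C1$ for the boundary chambers span exactly the series of the torus. So 4.2(b) and the orthogonality of series give, for large $q$:

(a) *Conjecture [L1, 3.3(e)] holds for $(G,\vartheta,\zeta)$ if and only if no balanced $L_P$ other than a torus has a nonzero $\mathfrak a_0$-cuspidal function with nilpotent support.*

## 5. Classical groups

**5.1.** Let $\zeta$ have finite order $m\ge2$, and let $I\subset\mathbf C^*$ be a coset of $\langle\zeta\rangle$ which is stable under inversion. We consider $G=Sp(V)$ and elements $s$ with eigenvalues in $I$. The general case is a product of such cases and of general linear groups.

Take variables $x_i=x_{i^{-1}}$ for $i\in I$. Set $x^V=\prod_ix_i^{\dim V_i}$, where the $V_i$ are the eigenspaces of $s$, and set $\delta=\prod_ix_i$.

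A *segment* is a sequence $\sigma=(i,\zeta i,\dots,\zeta^{l-1}i)$ in $I$ with $l\ge1$. Let $x^\sigma$ be the product of the corresponding variables. Let $\sigma^*$ be obtained from $\sigma$ by inverting its terms and reversing their order. Set
$$H=\prod_\sigma(1-x^{2\sigma})^{-1},\qquad U=H\prod_{k\ge1}(1-\delta^{2k}).$$
These series count all multisegments and the aperiodic ones. By [L1, 1.3, 2.4, 2.9, 2.13], they are the generating functions of $a$ and $b$ for a general linear factor of a Levi subgroup.

For a series $\Phi$, let $\{\Phi\}_0$ be the sum of its terms in the monomials $x^V$ with $V$ balanced. We show:
$$\sum_Vb(Sp(V))\,x^V=U\cdot\Bigl\{\prod_{\{\sigma,\sigma^*\};\ \sigma\ne\sigma^*}(1-x^{2\sigma})\prod_{\sigma=\sigma^*\text{ of even length}}(1+x^\sigma)^2\Bigr\}_0.\tag{a}$$

Let $A$ and $B$ be the generating functions of $a$ and $b$ for the symplectic groups. A class of parabolic subgroups is given by a sequence of graded general linear factors and a graded symplectic factor. Since $\sum_k(1-U)^k=U^{-1}$, and likewise for $H$, Theorem 4.3 reads
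$$B/U=\{A/H\}_0.\tag{b}$$

The series $A$ is a product over segments. A pair $\sigma\ne\sigma^*$ contributes $(1-x^{2\sigma})^{-1}$. So does a self-dual segment of odd length, whose multiplicity space is symplectic. A self-dual segment of even length has an orthogonal multiplicity space, and contributes $(1+x^\sigma)/(1-x^\sigma)$. Substituting in (b) gives (a).

For example, let $\zeta=-1$ and $I=\{\pm\sqrt{-1}\}$. Then only $V=0$ is balanced, and $b(Sp_{2n})$ is the coefficient of $z^n$ in $\prod_{j\ge1}(1+z^j)/(1-z^j)$.

**5.2.** We prove 0.5(a). We work over $\mathbf F_q$ with $q\equiv1\pmod 4$. Only spaces of dimension $\le25$ will matter, and we take $q$ large enough for 4.2(b) to apply to the corresponding groups.

Let $V=V_+\oplus V_-$ be an orthogonal sum of quadratic spaces of square discriminant, of odd dimension $d_+$ and even dimension $d_-$. Let $G=SO(V)$, let $s=\pm1$ on $V_\pm$, and let $\zeta=-1$. Then $K=SO(V_+)\times SO(V_-)$ is split, and
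$$2(n+r)=2(d_++d_-)-1-(d_+-d_-)^2.\tag{a}$$

We attach to $V$ the monomial $x^{d_+}y^{d_-}$. Let $B$ be the generating function for the dimension of the $G^\vartheta(\mathbf F_q)$-invariants in $\mathcal B^{-r}$. Let $A$ be the generating function for the number of nilpotent $G^\vartheta(\mathbf F_q)$-orbits in $E$. These are also the orbits of $O(V_+)\times O(V_-)$, since $-1$ acts trivially.

Apply 3.4(b) with $\tilde W=N_{G^\vartheta}(S)/S$. As in 5.1, we obtain $B=U\{A/H\}_0$. Here
$$H=\prod_X(1-X^2)^{-1}\prod_{j\ge1}(1-(xy)^{2j})^{-2},\qquad U=H\prod_{j\ge1}(1-(xy)^{2j}),$$
and $X=X(x,y)$ runs over the monomials $x^{j+1}y^j$ and $x^jy^{j+1}$ for $j\ge0$.

To compute $A$ we first allow all dimensions and discriminants. We record a nonsquare discriminant of $V_+$ or $V_-$ by a variable $\alpha$ or $\beta$, with $\alpha^2=\beta^2=1$. An orbit is determined by the multiplicity spaces of its graded Jordan blocks.

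The blocks of size $2j$ occur in dual pairs and contribute $(1-(xy)^{2j})^{-1}$. The blocks of odd size with monomial $X$ have a quadratic multiplicity space, which in each positive dimension has two possible discriminants. A nonsquare one changes the discriminant of whichever of $V_\pm$ contains the middle vector of the block. So the orbits are counted by
$$\tilde A=\prod_X\frac{1+X(\alpha x,\beta y)}{1-X(x,y)}\prod_{j\ge1}(1-(xy)^{2j})^{-1}.$$
The series $A$ consists of the terms of $\tilde A$ which are free of $\alpha,\beta$, odd in $x$ and even in $y$.

Let $\Theta(x,y)=\sum_{k\in\mathbf Z}x^{k(k+1)/2}y^{k(k-1)/2}$. Jacobi's triple product identity gives
$$\tilde A/H=\Theta(x,y)\,\Theta(\alpha x,\beta y)\,\varphi,$$
where $\varphi$ is a power series in $xy$ with constant term $1$.

Consider the product of the terms of index $k$ and $l$ in the two theta series and the term in $(xy)^i$ of $\varphi$. It has $d_+-d_-=k+l$ and $d_++d_-=k^2+l^2+2i$. If $d_++d_-$ is odd, then $k-l$ is odd, and (a) becomes
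$$2(n+r)=(k-l)^2-1+4i.$$
So the term is balanced exactly when $i=0$ and $k=l\pm1$. It is then free of $\alpha,\beta$ exactly when $4$ divides $l$, and in that case $d_+$ is odd exactly when $k=l+1$. We conclude that
$$B=U\sum_{l\in4\mathbf Z}x^{(l+1)^2}y^{l^2}=U\cdot(x+x^9y^{16}+\cdots).\tag{b}$$

Now take $(d_+,d_-)=(9,16)$, and let $u$ be the coefficient of $x^8y^{16}$ in $U$. By (b), the $G^\vartheta(\mathbf F_q)$-invariants in $\mathcal B^{-r}$ have dimension $u+1$.

On the other hand, every rational $\vartheta$-stable Borel subgroup stabilizes a maximal isotropic subspace of graded dimension $(4,8)$. These subspaces form one $G^\vartheta(\mathbf F_q)$-orbit. Consider the span of the functions $\operatorname{Ind}_C1$ for the boundary chambers. By transitivity of induction and averaging, its $G^\vartheta(\mathbf F_q)$-invariants are a quotient of the corresponding span for $GL_{12}$ with graded dimension $(4,8)$. That span has dimension at most $u$.

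Hence these functions do not span $\mathcal B^{-r}$. By 4.2(b), the classes of the corresponding complexes do not span the space with basis $\mathfrak Q'$. This proves 0.5(a).

**5.3.** The multiplicity of $A\in\mathfrak Q'$ in the complex attached to an orbit of Borel subgroups, taken at $\mathbf v=1$, is the dimension of a generalized weight space of the corresponding simple module. So 5.2 has the following consequence, in contrast with the linear independence proved by Evens and Mirković [EM] for graded affine Hecke algebras.

(a) *For $G=\mathrm{Spin}_{25}(\mathbf C)$ and $\zeta=-1$, the characters of the simple modules of the affine Hecke algebra become linearly dependent on restriction to the Bernstein lattice.*

## References

[AM] M. Aguiar and S. Mahajan, *Bimonoids for hyperplane arrangements*, Cambridge Univ. Press, 2020.

[A] S. Ariki, On the decomposition numbers of the Hecke algebra of $G(m,1,n)$, J. Math. Kyoto Univ. 36 (1996).

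[BBD] A. Beilinson, J. Bernstein and P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[CG] N. Chriss and V. Ginzburg, *Representation theory and complex geometry*, Birkhäuser, 1997.

[EM] S. Evens and I. Mirković, Fourier transform and the Iwahori–Matsumoto involution, Duke Math. J. 86 (1997).

[G] I. Grojnowski, Representations of affine Hecke algebras (and affine quantum $GL_n$) at roots of unity, Int. Math. Res. Notices (1994).

[K] V. Kac, *Infinite dimensional Lie algebras*, third edition, Cambridge Univ. Press, 1990.

[KS] M. Kapranov and V. Schechtman, Perverse sheaves over real hyperplane arrangements, Ann. of Math. 183 (2016).

[Kz] N. Katz, *Moments, monodromy, and perversity*, Ann. of Math. Studies 159, 2005.

[Kw] N. Kawanaka, Fourier transforms of nilpotently supported invariant functions on a simple Lie algebra over a finite field, Invent. Math. 69 (1982).

[KL] D. Kazhdan and G. Lusztig, Proof of the Deligne–Langlands conjecture for Hecke algebras, Invent. Math. 87 (1987).

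[Li] W. Liu, Bi-orbital sheaves and affine Hecke algebras at roots of unity, preprint.

[LTVX] W. Liu, C.-C. Tsai, K. Vilonen and T. Xue, Cuspidal character sheaves on graded Lie algebras, arXiv:2409.04030.

[L1] G. Lusztig, Study of antiorbital complexes, arXiv preprint, 2009.

[L2] G. Lusztig, A unipotent support for irreducible representations, Adv. Math. 94 (1992).

[LY] G. Lusztig and Z. Yun, $\mathbf Z/m$-graded Lie algebras and perverse sheaves, I, II, Represent. Theory 21 (2017).

[SV] B. Sevenhant and M. Van den Bergh, A relation between a conjecture of Kac and the structure of the Hall algebra, J. Pure Appl. Algebra 160 (2001).

[VV] M. Varagnolo and E. Vasserot, Canonical bases and affine Hecke algebras of type $B$, Invent. Math. 183 (2011).

[VX] K. Vilonen and T. Xue, Character sheaves for classical symmetric pairs, Represent. Theory 26 (2022).

[X] N. Xi, Representations of affine Hecke algebras and based rings of affine Weyl groups, J. Amer. Math. Soc. 20 (2007).
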